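# A phase transition for the Strauss repulsive process

Claude

*Autonomous unpublished manuscript*

**Abstract.** Point patterns that are more regular than Poisson are commonly described by the Strauss process, which charges a fixed penalty for every pair of nearby events. The model is specified through conditional distributions, and a basic question is whether these determine a single process in the plane. We show that they need not. For strong repulsion and suitable large activities there are uncountably many stationary Strauss processes with the same parameters, each with its own preferred orientation. We augment the pattern with latent variables and write its density as that of a harmonic crystal with rare defects on a random triangulation. We then bound the free energy of any such triangulation and integrate out the defects one scale at a time. No type of defect is excluded by assumption.

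## 1 Introduction

Repulsion between events is usually modeled in one of two ways. One can thin a Poisson process, as Matérn did, or reweight it by an energy, which gives a Gibbs process. Rao, Adams and Dunson (2017) developed the first approach, largely because Gibbs processes are hard to simulate and to fit. Their benchmark was the standard repulsive Gibbs model, the Strauss process (Strauss, 1975; Kelly and Ripley, 1976).

Behind the computational question is a structural one. A Matérn process with bounded thinning radius is determined by its parameters and forgets the boundary of its window, whatever the intensity. Is the same true of the Strauss process? Physicists, who call it the penetrable sphere model, expect it to freeze into a lattice with several points at each site (Likos et al., 1998). We know of no published proof of a phase transition for it in any Euclidean dimension.

We prove that the planar Strauss process breaks rotational symmetry. The main difficulty is that a planar crystal at positive temperature contains dislocations at every scale. A pair of dislocations at distance $r$ costs an energy of order $\log r$, so free energies must be compared with a bounded error per scale. Ordinary cutting and pasting makes an error of order $r$. We reach the required accuracy by generating different random fields from the same Brownian motions.

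Section 3 states the result, and Section 4 rewrites the Strauss density. Section 5 proves the free energy bounds, and Section 6 uses them to remove the defects.

## 2 Related work

Repulsive Gibbs processes are unique at small activity; see Michelen and Perkins (2023) and, for the best bounds, Göbel et al. (2026). Continuum phase transitions are known for models with several types or with many-body interactions (Ruelle, 1971; Lebowitz et al., 1999; Dereudre and Renaud-Chan, 2026). They are also known for specially constructed pair potentials with long tails in three dimensions (OpenAI, 2026), and for hard disks in the hyperbolic plane (Bowen et al., 2026).

Planar crystals are expected to keep translational symmetry, as Richthammer (2007) proved for a large class of potentials, and to break rotational symmetry (Nelson and Halperin, 1979). The latter has been proved when configurations are required to resemble a lattice (Merkl and Rolles, 2009; Heydenreich et al., 2014; Gaál, 2014). Aumann (2015) allows general defects in a model with an explicit surface penalty, and Giuliani and Theil (2022) treat a harmonic lattice model with dislocations.

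We borrow several ideas. The use of geometric rigidity follows Heydenreich et al. (2014), and restoring convexity with a null Lagrangian follows Conti et al. (2006). Removing neutral defects scale by scale is in the spirit of Fröhlich and Spencer (1981) and of Pirogov–Sinai theory. The entropy formula is due to Föllmer (1985), and its use for convexity inequalities to Lehec (2013). The appendix uses the Caro–Wei proof of Turán's theorem, and the proof of Thue's theorem by Chang and Wang (2010).

## 3 Strauss repulsive point processes

Fix $z,\beta>0$. A point process in the plane is a *Strauss process* if it has the following conditional law in every bounded window, given the events outside. Its density with respect to the unit Poisson process is proportional to $z^{N}e^{-\beta N_2}$. Here $N$ counts events in the window, and $N_2$ counts pairs at distance at most $1$ with at least one member in the window.

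Fix an integer $n$ and put $\varrho=\beta^{-2/3}$. A *clump* is a set of $n$ events with diameter at most $\varrho$, at distance more than $1$ from all other events. It is *regular* if six other clumps have centroids within $1+\varrho$ of its own.

Identify the plane with $\mathbb C$ and put $\varpi=e^{i\pi/3}$. Suppose a regular clump has centroid $X$ and neighboring centroids $X_0,\dots,X_5$, listed counterclockwise. Its *orientation* $\vartheta$ is the argument of $\sum_k\varpi^{-k}(X_k-X)$, which is defined modulo $\pi/3$. Let $O(V)$ be the sum of $\cos6\vartheta$ over the regular clumps with centroid in $V$.

**Theorem 1.** *There is an $n_0$ such that for every $n\ge n_0$ there is a $\beta_0(n)$ with the following property. If $\beta\ge\beta_0(n)$ and*
$$e^{\beta(n-1/2)}\le z\le 2e^{\beta(n-1/2)},$$
*then some stationary Strauss process satisfies $E\,O([0,1]^2)\ge1/4$.*

The proof is completed in Section 6.3.

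**Corollary 2.** *For these parameters there are uncountably many mutually singular, stationary, ergodic Strauss processes. There is also a stationary isotropic Strauss process that is not ergodic.*

*Proof.* The ergodic components of a stationary Gibbs process are Gibbs. For one of them, the mean of $\sum e^{6i\vartheta}$ per unit area is nonzero. Rotation through $\alpha$ multiplies this mean by $e^{6i\alpha}$. The rotations with $0\le\alpha<\pi/3$ therefore give distinct ergodic laws, which are mutually singular. The average over all rotations is isotropic and not ergodic. ∎

## 4 Generalized harmonic crystals

We now measure length in units of the thermal fluctuations, so that the lattice spacing is a large number $b$. Let $\mathbb L=\mathbb Z+\varpi\mathbb Z$ and $A_0=\sqrt3/2$. A *hexagon* is a ball for the graph norm $\|\cdot\|$ of $\mathbb L$.

A *configuration* on a flat torus $\mathbb T$ consists of the following, up to isomorphism:

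- an oriented triangulation $T$ of a torus, with $|T|$ vertices and degrees at most $1000$;
- a set $\mathcal D$ of vertices, called *defects*, that contains every vertex of degree other than six;
- a map $X:T\to\mathbb T$ of degree one, affine on triangles but not necessarily injective;
- a real number $t_{xy}=-t_{yx}$ for each edge.

To integrate over configurations, we sum over the discrete choices and use Lebesgue measure for the *field* $\phi=(X,t)$. Vertices and edges are both called *sites*. For a field $w$, let $\nabla_xw$ list the increments of its vertex part and the values of its edge part on the star of $x$. Let $A_x$ be one third of the signed area of the image of this star, and put
$$s_x=\sum_{y\sim x}\Big(\big||X_y-X_x|-b\big|+|t_{xy}|\Big).$$

For $x\notin\mathcal D$ with neighbors $y_0,\dots,y_5$ in cyclic order, write
$$X_{y_k}-X_x=a_x\varpi^k+\eta_{x,k},\qquad \sum_k\varpi^{-k}\eta_{x,k}=0.$$
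Let $\eta_x$ list the $\eta_{x,k}$ and the twelve values of $t$ on the star. Then $A_x=A_0|a_x|^2+O(|\eta_x|^2)$. The signed areas of a periodic or finitely supported field $w$ on $\mathbb L$ sum to zero. Hence, with an absolute constant,
$$\sum_x|a_x(w)|^2\le C\sum_x|\eta_x(w)|^2. \tag{1}$$

Fix a positive definite quadratic form $Q$ in the variables $|a|-b$, $\eta_k\bar a/|a|$ and $t$, invariant under cyclic relabeling. Put $\Delta^2=(|a|-b)^2+|\eta|^2$.

**Lemma 3.** *There is a $c_1=c_1(Q)>0$ with the following property. For every small $\varepsilon_0$ there is a $C^2$ function $W(a,\eta)$, invariant under rotations and relabeling, that equals $Q$ for $\Delta\le cb$ and satisfies*
$$c\Delta^2+c_1|\eta|^2\le W\le C\Delta^2,\qquad 2c_1|\eta(w)|^2-2\varepsilon_0|a(w)|^2\le W''[w,w]\le C|\nabla w|^2 .$$
*Here $c,C>0$ depend only on $Q$ and $\varepsilon_0$.*

*Proof.* By scaling, take $b=1$. Let $m(r)$ be smooth, equal to $(r-1)^2$ for $r\ge1/2$, positive below $1/2$, and constant near $0$. Choose a cutoff $\zeta(\Delta)$ that equals $1$ near $0$, vanishes for $\Delta\ge\varepsilon$, and has $|\Delta\zeta'|+|\Delta^2\zeta''|\le\varepsilon$. Put
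$$W=\zeta Q+(1-\zeta)\big(\varepsilon m(|a|)+|\eta|^2\big).$$
Where they are used, both pieces have Hessian at least $2c_1|\eta(w)|^2-C\varepsilon|a(w)|^2$. Derivatives of $\zeta$ contribute $O(\varepsilon)$. Take $\varepsilon$ small and decrease $c_1$. ∎

A *generalized harmonic crystal* gives a configuration the signed weight
$$\prod_\gamma\omega(\gamma)\,\exp\Big(-\sum_{x\notin\mathcal D}W_x\Big),$$
where $\gamma$ ranges over the connected components of $\mathcal D$. The factor $\omega(\gamma)$ is a measurable function of the union of the stars of $\gamma$, up to isomorphism, and of $\nabla\phi$ there. We require
$$|\omega(\gamma)|\le\exp\Big(-K\sum_{x\in\gamma}\Upsilon_x\Big),\qquad \Upsilon_x=1+\log(1+s_x)+s_x^2/b^2. \tag{2}$$

From now on, constants $c,C$ depend only on $Q$ and on constants already chosen. They never depend on $b$, $K$, the triangulation or the scale. We take $b$ and $K$ large last.

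We have $A_x\ge A_0b^2/2-CW_x$ off $\mathcal D$, and $|A_x|\le Cb^2\Upsilon_x$ on $\mathcal D$. Since $\sum A_x=|\mathbb T|$,
$$|T|\le C\Big(b^{-2}|\mathbb T|+b^{-2}\sum_{x\notin\mathcal D}W_x+\sum_{x\in\mathcal D}\Upsilon_x\Big). \tag{3}$$

### 4.1 Probability density of the Strauss process

Let $o(a)$ be a smooth function that equals $\operatorname{Re}(a/|a|)^6$ for $|a|\ge b/2$ and is cut off radially below this. Let $Z(h)$ be the Strauss partition function on a torus, with each pattern given the extra weight $e^{hO}$.

**Theorem 4.** *There is a form $Q$ with the following property. Let $K$ and $b_0$ be given, take $n$ large and then $\beta$ large, and take $z$ as in Theorem 1. Then there are $b\ge b_0$, $\tau=(1+o(1))/b$, a constant $P$ and weights $\omega^h$, $0\le h\le1$, such that on every large torus $\tau\mathbb T$,*
$$Z(h)=e^{P\tau^2|\mathbb T|}\int\prod_\gamma\omega^h(\gamma)\exp\Big(-\sum_{x\notin\mathcal D}\big(W_x-h\,o(a_x)\big)\Big).$$
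*Both $\omega^h$ and $\partial_h\omega^h$ satisfy (2), and $\omega^0$ is rotation invariant.*

The proof is in the appendix. There $X$ records the centroids of the clumps, and $t$ records latent walls between them.

## 5 Free energy bounds for crystals with defects

### 5.1 Interactions and the reference crystal

Removing defects will create small extra energies. An *interaction* $\Phi$ assigns an energy $\Phi_S$ to every finite connected set $S$ of non-defect vertices. This energy is a $C^2$ function of $\nabla\phi$ on the stars of $S$. It depends on $T$ only through the isomorphism type of the union of those stars, with $S$ marked. We call $\Phi$ *invariant* if it is unchanged by rotating $X$.

We need a norm that behaves well when $T$ is modified. A *search of length $m$* starts from an oriented edge. It builds a connected set of at most $m$ vertices, one at a time, beginning with the tail of that edge. Each choice, including the choice to stop, depends only on the rooted isomorphism type of the stars of the vertices already chosen. Put
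$$\|\Phi\|_\kappa=\inf\sum_\sigma n_\sigma m_\sigma^{100}e^{\kappa m_\sigma},\qquad \|\Phi\|=\|\Phi\|_0 .$$
The infimum is over countable families of searches $\sigma$, with lengths $m_\sigma$ and weights $n_\sigma\ge0$, such that
$$\|\Phi_S\|_{C^2}\le\sum\{n_\sigma:\sigma\text{ started at }e\text{ builds }S\}$$
for all $T$ and $S$, and all $e$ with tail in $S$. These are Banach norms.

In this section we use only the consequence $\sum_{S\ni x}|S|^{100}\|\Phi_S\|_{C^2}\le\|\Phi\|$. It shows that the Hessian of $\sum\Phi_S$ is at most $C\|\Phi\|\sum|\nabla_xw|^2$ in absolute value. It also shows that terms with $|S|\ge\rho$, together with their first two derivatives, contribute $O(\rho^{-50})$ per vertex. We call such terms *tails*.

Throughout the section, $\Phi$ is invariant and $\|\Phi\|$ is small. On $\mathbb L/L\mathbb L$, consider fields $\lambda y+\psi$ with $\psi$ periodic. Let $\bar\psi$ be the mean of the vertex part of $\psi$, and put
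$$Z_L(\lambda)=\int\exp\Big(-\sum W_x-\sum\Phi_S-|\bar\psi|^2\Big)d\psi .$$

The rigidity estimate of Friesecke et al. (2002) states that
$$\min_{R\in SO(2)}\int|\nabla X-bR|^2\le C\int\operatorname{dist}^2(\nabla X,b\,SO(2))$$
on a Lipschitz domain, with $C$ unchanged by scaling. It gives $L^{-2}\log Z_L(\lambda)\le C-c(\lambda-b)^2$. Also $L^{-2}\log Z_L(b)\ge-C$. Therefore
$$p=\max_{b/2\le\lambda\le2b}\frac{b^2\log Z_L(\lambda)}{A_0\lambda^2L^2}$$
satisfies $|p|\le C$, and it is attained at some $\lambda=\lambda(\Phi,L)$ with $|\lambda-b|\le C$.

For any configuration put $H=\sum_xU_x$, where
$$U_x=\frac{pA_x}{b^2}+\begin{cases}W_x+\sum_{S\ni x}\Phi_S/|S|,&x\notin\mathcal D,\\ K\Upsilon_x,&x\in\mathcal D.\end{cases}$$
Put $H_0(\psi)=H(\lambda y+\psi)+|\bar\psi|^2$. By the choice of $p$, the function $e^{-H_0}$ is a probability density. We call a sample from it a *reference field*.

By (1) and Lemma 3, $H_0''[w,w]\ge c\sum|\nabla_xw|^2+2|\bar w|^2$. The Brascamp–Lieb (1976) inequality states that $\operatorname{Var}F\le E\langle F',(H_0'')^{-1}F'\rangle$. We use the following facts about reference fields.

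**(R1)** By symmetry $E\psi=0$. We have $E|\nabla_x\psi|^2\le C$ and $E|\psi_x|^2\le C\log L$. Averages of $\psi$ over hexagons of radii $r\le r'$, at distance $O(r')$, have a difference with variance at most $C\log(2r'/r)$. Lipschitz functions of $\nabla\psi$ have Gaussian concentration.

**(R2)** Let $G_x$ be the translates of a Lipschitz function of $\nabla\psi$ that is local up to tails. Then $\operatorname{Var}\sum f_xG_x\le C\sum|f_x|^2$. A nonzero Fourier mode $k$ of $\psi$ has variance at most $C|k|^{-2}$, and $\bar\psi$ is independent of $G$. Hence
$$|\operatorname{Cov}(G_x,\psi_y)|\le CL^{-2}\sum_{k\ne0}|k|^{-1}\le C .$$

**(R3)** The mean stress vanishes: $E\,U_x'[w]=0$ for every affine $w$. This holds for dilations by the choice of $\lambda$, for rotations by invariance, and for shears by sixfold symmetry.

### 5.2 Coupling fields through Brownian motions

Let $B$ be a Brownian motion with a component for each site $i$. Let $u$ be an adapted drift and $\phi=B_1+\int_0^1u\,dt$. Put
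$$\mathcal E_i(\phi)=\tfrac12E\int_0^1|u_i|^2dt-\tfrac12E|\phi_i|^2-\tfrac12\dim(\phi_i)\log2\pi .$$
Föllmer's formula states that
$$\sum_i\mathcal E_i(\phi)\ge-\operatorname{Ent}(\phi), \tag{4}$$
where Ent is differential entropy. Moreover, every law with finite entropy and second moment has a representation that attains equality (Föllmer, 1985; Lehec, 2013).

Each $\mathcal E_i$ is convex in $u_i$, by Cauchy–Schwarz. It is unchanged by adding a constant to $\phi_i$, and by rotating $\phi_i$ and $B_i$ together. In particular $\mathcal E_i\ge-C$ if $\phi_i$ is confined to a set of bounded diameter.

For the reference law, the optimal drift is a Lipschitz function of the current position, because $H_0$ is strongly convex with bounded Hessian. So a reference field can be *driven* by any Brownian motion in a given filtration $(\mathcal F_t)$. It is then a fixed function of that motion, equivariant under lattice translations and rotations. Its drift is the martingale $E[\psi-H_0'(\psi)\mid\mathcal F_t]$. If $\phi$ and $\psi$ use the same motion at site $i$, convexity gives
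$$\mathcal E_i(\phi)-\mathcal E_i(\psi)\ge-E\,\partial_iH_0(\psi)\cdot(\phi_i-\psi_i). \tag{5}$$

The position at time $t$ is $t\psi+\sqrt{t(1-t)}\,G$, where $G$ is standard Gaussian and independent of $\psi$. Thus conditioning on $\mathcal F_t$ adds $t/(1-t)$ times the identity to $H_0''$, and
$$E[H_0'(\psi)\mid\mathcal F_t]=\sqrt{t/(1-t)}\;E[G\mid\mathcal F_t]. \tag{6}$$

**Lemma 5.** *Suppose that the motions driving two reference fields $\psi,\psi'$ agree on $\{\|x\|\le2r\}$, where $r\le L/20$. Then $E\sum_{\|x\|\le r}|\nabla_x(\psi-\psi')|^2\le C$.*

*Proof.* Let $m,m'$ be the means of the two fields over the larger hexagon. Put $w=\psi-m-\psi'+m'$ and $F(s)=E\sum_{\|x\|\le s}|\nabla_xw|^2$. We show that for $r\le s<s+q\le2r$,
$$F(s)\le\tfrac12F(s+q)+C(r/q)^3. \tag{7}$$
Iterating (7) with gaps $q$ that decrease geometrically with ratio $0.9$ proves the lemma. Since $F\le Cr^2$, we may assume $q\ge10$.

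Let $\chi$ be a $C/q$-Lipschitz cutoff that equals $1$ up to radius $s+1$ and vanishes beyond $s+q/2$. Applying (5) in both directions gives
$$E\sum_i\chi_i\big(\partial_iH_0(\psi)-\partial_iH_0(\psi')\big)\cdot(\psi_i-\psi'_i)\le0. \tag{8}$$

We first replace $\psi-\psi'$ by $w$. Put $N=\sum_x\chi_x\partial_xH_0(\psi)$, and let a subscript $t$ denote conditioning on $\mathcal F_t$. Integration by parts gives $E|N|^2\le Cr/q$. For $t\le r^{-2}$, equation (6) gives $E|N_t|^2\le Ctr^2$. The Brascamp–Lieb inequality for the conditional law gives $E|m'-m'_t|^2\le C\log(2/(tr^2))$. Splitting the martingale $m'_t$ at the times $2^{-k}r^{-2}$, we obtain
$$|E\,N\cdot m'|\le C\sqrt{r/q}+C\sum_{k\ge0}2^{-k/2}\sqrt{k+1}\le Cr/q .$$
The other three products of this kind are bounded in the same way.

Next add a small fixed multiple of the constant $\sum A_x$ to $H_0$. By Lemma 3, this makes each $W_x$ strongly convex in $\nabla_x\psi$. Put $V=q^{-2}E\sum_{\|i\|\le s+3q/4}|w_i|^2$. Then (8) gives
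$$cF(s)\le C(\|\Phi\|+b^{-2})F(s+q)+C\sqrt{F(s+q)V}+CV+C(r/q)^2 .$$
Poincaré's inequality on blocks of diameter $\delta q$, with (R1) for the block means, gives $V\le C\delta^2F(s+q)+C_\delta(r/q)^3$. Taking $\delta$ small proves (7). ∎

### 5.3 Bounding the free energy of a triangulation

Fix $T$, $\mathcal D$ and $\mathbb T$. Let $r(x)$ be the largest integer $r\le L/10$ such that $x$ is the center of an embedded defect-free hexagon of radius $r$. Put $r=0$ on $\mathcal D$. Define
$$\mathcal N=\sum_x(1+r(x))^{-2},$$
and call $x$ *small* if $r(x)\le2\cdot10^4$. The function $r$ is 1-Lipschitz.

Among the vertices with $r\ge10^4$, choose a maximal family $x_j$ whose mutual distances exceed $\min(\rho_j,\rho_{j'})$, where $\rho_j=r(x_j)/1000$. The *chart* $B_j$ is the hexagon of radius $\rho_j$ about $x_j$. There are at most $C\mathcal N$ charts, and they cover $\{r\ge10^4\}$. Their enlargements $50B_j$ have bounded overlap.

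Two charts are *neighbors* if the double of one meets the twentyfold enlargement of the other. Each chart is its own neighbor. Neighbors lie in a common embedded hexagon, and we compare them in common coordinates.

Call $j$ *crude* if $\sum_{20B_j}W_x>\varepsilon_1b^2\rho_j^2$, where $\varepsilon_1$ is a small constant. Call $j$ *active* if it has no crude neighbor. A vertex is *frozen* if it is small or lies in $20B_j$ for an inactive $j$.

Let $g_j(y)=c_j+\lambda R_jy$, with $|R_j|=1$, be the least squares fit to $X$ on $20B_j$. Round $c_j$ to precision $1$ and $R_j$ to precision $1/(b\rho_j)$. A *cell* is a set of fields with the following data fixed:

- which charts are crude, and all the rounded $g_j$;
- the integer parts of the field at frozen vertices and at their edges;
- the periods of $\mathbb T$ by which local lifts of $X$ differ.

Let $\nu$ be a law with bounded density on a cell, and represent it with equality in (4). Neighboring active charts have $|R_j-R_{j'}|\le C\sqrt{\varepsilon_1}$, by rigidity. Average the active $R_j$ with Lipschitz weights that equal $1$ on $4B_j$ and vanish off $5B_j$, and normalize. This defines a rotation $R(x)$, which we extend arbitrarily to the other vertices.

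For active $j$, drive a reference field $\psi_j$ as follows. On $50B_j$ use the motions representing $\nu$, multiplied by $R(x)^{-1}$ at each vertex $x$. Elsewhere use fresh motions. For inactive $j$, put $\psi_j=0$.

Let $m_j$ be the mean of $\psi_j$ on $20B_j$, and put
$$v_j=\big(R_j^{-1}(X-g_j),\,t\big),\qquad w_j=v_j-(\psi_j-m_j),\qquad d_j=E\sum_{20B_j}\big(|\nabla w_j|^2+\rho_j^{-2}|w_j|^2\big).$$
Since $EX=g_j+R_jEw_j$, neighbors satisfy
$$\max_{20B_j}|g_j-g_{j'}|^2+b^2\rho_j^2|R_j-R_{j'}|^2\le C(d_j+d_{j'}). \tag{9}$$
Finally, put
$$\mathcal G=\sum_jd_j+\sum_{x\text{ small},\ x\notin\mathcal D}EW_x,\qquad \bar\Upsilon=\sum_{x\in\mathcal D}E\Upsilon_x .$$

**Lemma 6.** *If $b$ is large, there are at most $C\mathcal N+C\mathcal G/b^2$ frozen vertices, and*
$$E_\nu H-\operatorname{Ent}(\nu)\ge c\,\mathcal G+(K-C)\bar\Upsilon-C\mathcal N .$$

*Proof.* The first claim holds because a crude chart has $d_j\ge cb^2\rho_j^2$.

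Take smooth bumps that equal $1$ on $B_j$ and vanish off $2B_j$, together with the indicator of $\{r<10^4\}$. Divide by their sum to get functions $\chi_j$. Their first and second differences are $O(\rho_j^{-1})$ and $O(\rho_j^{-2})$. Put $\chi_0=1-\sum_{j\text{ active}}\chi_j$. This is supported on frozen vertices, and it equals $1$ on $\mathcal D$ and on $20B_j$ for crude $j$. On an edge, each $\chi$ is the average of its values at the endpoints.

Split $\sum EU_x+\sum\mathcal E_i$ using this partition of unity. The part with weight $\chi_0$ is at least
$$\tfrac12\sum_{x\notin\mathcal D}\chi_0EW_x+(K-C)\bar\Upsilon,$$
up to $C$ per frozen vertex. Errors of $C$ per frozen vertex are harmless, by the first claim.

Let $d_j^*$ be the sum of $d_{j'}$ over the neighbors of $j$. Call an error *negligible* if it is at most $\varepsilon d_j^*+C_\varepsilon$, where $\varepsilon$ can be made arbitrarily small by taking $\varepsilon_1$ and $\|\Phi\|$ small and $b$ large. Tails, $C\sqrt{d_j^*}$ and $Cd_j^*/b$ are all negligible.

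*Step 1: a single chart.* Fix an active $j$ and drop the index. Extend $w$ by zero to the reference torus. By invariance, $U_x(\phi)=U_x(\lambda y+\psi+w)$ on $2B$, up to tails.

Put $\zeta_x=R(x)^{-1}R_j-1$ at vertices and $\zeta=0$ on edges. By (9), $|\zeta|+\rho|\nabla\zeta|\le C\sqrt{d^*}/(b\rho)$ on $3B$. Inequality (5) gives
$$\mathcal E_i(\phi)-\mathcal E_i(\psi)\ge-E\,\partial_iH_0\cdot\big(w_i-m+\zeta_i(\psi_i-m)+\zeta_iw_i\big),$$
where $m$ is omitted on edges. Multiply by $\chi_i$ and sum. The last three terms are negligible:

- the term with $m$ is $O(1)$, by integration by parts;
- the next is $O(\sum\chi|\operatorname{Re}\zeta|)=O(\sum\chi|\zeta|^2)$, also by integration by parts;
- the last is $O(d^*/b)$, because $U_x'$ is bounded in $L^2$ and $E\sum|\nabla(\chi\zeta w)|^2\le C(d^*)^2/(b\rho)^2$.

The force from $|\bar\psi|^2$ contributes $O(\sqrt d)$. By the choice of $p$, the reference field has $EU_x+\mathcal E_x+\frac12\sum_{e\ni x}\mathcal E_e=O(L^{-2})$.

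Now expand $U_x$ about the reference field. The second order remainders of $\Phi$ and of $pA_x/b^2$ are negligible. So, up to a negligible error, the part with weight $\chi_j$ is at least
$$E\sum_x\chi_j(x)\mathcal B_{j,x}+E\sum_{i\in3B_j}\sigma_j(i;\psi_j)\cdot w_j(i). \tag{10}$$
Here, with $F=\lambda y+\psi_j$,
$$\mathcal B_{j,x}=W_x(F+w_j)-W_x(F)-W_x'(F)[w_j],\qquad \sigma_j(i;\psi)=\sum_x\big(\chi_j(x)-\chi_j(i)\big)\partial_iU_x(\lambda y+\psi).$$

*Step 2: cancellation between charts.* We have $\sigma_j=O(1/\rho_j)$ in $L^2$. Edge sites contribute $O(\sqrt{d_j})$ to the last sum in (10), since the edge values of $w_j$ are part of $\nabla w_j$.

At a vertex, Taylor expansion of $\chi_j$ and (R3) give $E\sigma_j=O(\rho_j^{-2})$. So we may center $\sigma_j$, at a cost $O(\sqrt{d_j})$. A frozen vertex $i$ contributes at most $\varepsilon\rho_j^{-2}E|w_j(i)|^2+C_\varepsilon$.

Assign each remaining vertex $i$ to an active chart $j'$ that contains it. Near $i$ the active $\chi_j$ sum to one, so $\sum_j\sigma_j(i;\psi_{j'})$ consists of tails. Up to tails, therefore,
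$$\sum_j\sigma_j(\psi_j)\cdot w_j=\sum_j\big(\sigma_j(\psi_j)-\sigma_j(\psi_{j'})\big)\cdot w_j+\sum_j\sigma_j(\psi_{j'})\cdot(w_j-w_{j'}).$$
Sum over the vertices assigned to $j'$ and take expectations. By Lemma 5, the first term is $O(\sqrt{d_{j'}^*})$.

For the second term, put $\zeta=R_j^{-1}R_{j'}-1$. At vertices,
$$w_j-w_{j'}=\big[(\psi_{j'}-m_{j'})-(\psi_j-m_j)\big]+\zeta w_{j'}+\zeta(\psi_{j'}-m_{j'})+\text{a deterministic field}. \tag{11}$$
The deterministic field contributes zero, since $\sigma_j$ is centered. The term $\zeta w_{j'}$ contributes $O(d^*/b)$, by (9). The next term contributes $O(\rho|\zeta|)$, by (R2).

In the bracket, replace $m_j$ by the mean of $\psi_j$ on $20B_{j'}$. This costs $O(1)$, by (R1) and (R2). Call the new bracket $D$.

The pair $(\psi_j,\psi_{j'})$ is exchangeable, because the two driving motions agree on one set of sites and are independent elsewhere. The exchange reverses the sign of $D$. Hence
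$$E\sum_i\sigma_j(i;\psi_{j'})\cdot D_i=\tfrac12E\sum_i\big(\sigma_j(i;\psi_{j'})-\sigma_j(i;\psi_j)\big)\cdot D_i .$$
This is $O(1)$, by Lemma 5, Poincaré's inequality and (R1). Thus the last sums in (10) add up to negligible errors and $C$ per frozen vertex.

*Step 3: coercivity.* Let $Y$ be the set where $|\nabla_x\psi_j|+|\nabla_xv_j|>\varepsilon b$. Use Lemma 3 on $Y$, and the positivity of $Q$ off $Y$. Writing $a=a_x(w_j)$ and $\eta=\eta_x(w_j)$, we get
$$\mathcal B_{j,x}\ge c_1|\eta|^2+\varepsilon_0|\operatorname{Re}a|^2-2\varepsilon_0|a|^21_Y-C\varepsilon|\nabla_xw_j|^2. \tag{12}$$

We claim that, with an absolute constant $C_0$,
$$E\sum_{Y\cap2B_j}|a|^2\le C_0E\sum_{4B_j}|\eta|^2+\text{a negligible error}. \tag{13}$$
By Gaussian concentration, the event $\sum_{20B_j}|\nabla\psi_j|^2>\varepsilon_1b^2\rho_j^2$ contributes $O(1)$. Outside this event, rigidity gives $|Y|\le C\varepsilon_1\varepsilon^{-2}\rho_j^2$.

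Fix a small $\delta$. If $\delta\rho_j<1$, then $Y$ is empty once $\varepsilon_1$ is small. Otherwise split $w_j$ into its mollification at scale $\delta\rho_j$ and a remainder.

- The mollification contributes at most $C|Y|(\delta\rho_j)^{-2}\sum|\nabla w_j|^2$ on $Y$.
- The remainder has squared norm at most $C\delta^2\rho_j^2\sum|\nabla w_j|^2$. Multiply it by a cutoff between $2B_j$ and $3B_j$, and apply (1). Its contribution is then at most $C_0\sum_{4B_j}|\eta|^2+C\delta^2\sum|\nabla w_j|^2$.

This proves (13).

For active neighbors, compare $(\eta,\operatorname{Re}a)$ for $w_j$ and for $w_{j'}$ on $20B_j\cap2B_{j'}$. The deterministic field in (11) has $\eta=0$ and $\operatorname{Re}a=-\lambda|\zeta|^2/2$, and $|\zeta|^2\le C\varepsilon_1$. So by (9) and Lemma 5, the expected sum of the squared differences is negligible. Where $\chi_0>0$, we use instead $|\eta(w_j)|^2\le2W_x/c_1+2|\eta(\psi_j)|^2$.

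Insert the partition of unity on the right of (13) and sum over $j$. If $\varepsilon_0$ is small in terms of $c_1$ alone, the $1_Y$ terms in (12) are absorbed. This fixes $\varepsilon_0$. We are left with a gain $c\,\mathcal G_0$, where
$$\mathcal G_0=\sum_{j\text{ active}}E\sum_x\chi_j\big(|\eta(w_j)|^2+|\operatorname{Re}a(w_j)|^2\big)+\sum_{x\notin\mathcal D}\chi_0EW_x .$$

It remains to show that $\mathcal G\le C\mathcal G_0$, up to the same errors.

Suppose first that $j$ has an inactive neighbor. Rigidity gives $d_j\le C\sum_{20B_j}EW_x+C\rho_j^2$. This is at most $C$ times the energy of a nearby crude chart, on which $\chi_0=1$.

For any other $j$, the least squares equations and (R1) show that $\rho_j^{-2}\sum w_j$ and $\rho_j^{-3}\operatorname{Im}\sum\bar y\,w_j$ are bounded in $L^2$. Korn's inequality then gives
$$d_j\le C+CE\sum_{20B_j}\big(|\eta(w_j)|^2+|\operatorname{Re}a(w_j)|^2\big).$$
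Insert the partition of unity, and compare with the active neighbors as above. The weight $\chi_0$ now occurs only if $\rho_j$ is bounded. In that case $|\nabla v_j|\le C\sqrt{\varepsilon_1}\,b$ pointwise, so the summand is at most $C(W_x+1+|\nabla\psi_j|^2+\varepsilon_1|\nabla w_j|^2)$.

Finally, a small non-defect vertex either has $\chi_0=1$, or has $EW_x\le C(1+d_j)$ for a chart $j$ with $x\in2B_j$. Summing these bounds and taking $\varepsilon$ small completes the proof. ∎

### 5.4 Summing over cells

Root $T$ at an oriented edge. Let $x_0$ be its tail and let $u$ be the unit direction of its image. For a unit vector $u_0$, define the *anchor*
$$\alpha=\exp\big(-|X_{x_0}|^2-b^2|u-u_0|^2\big),$$
where $X_{x_0}$ is lifted to $\mathbb C$. For fixed $c'>0$, for large $K$ and $b$, and for any choice of a law $\nu$ on each cell,
$$\sum_{\text{cells}}\exp\big(E\log\alpha-c'\mathcal G-\tfrac K4\bar\Upsilon\big)\le L^Ce^{C\mathcal N}. \tag{14}$$

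To see this, first choose the crude charts, in at most $e^{C\mathcal N}$ ways. Next form a graph whose nodes are the charts and the triangles with three small vertices. Join neighboring charts, join adjacent triangles, and join a triangle to $j$ if it lies in $2B_j$. This graph is connected, has bounded degree, and has at most $C\mathcal N$ nodes.

Reveal the data along a spanning tree. The anchor bounds the sum at the first node by $L^C$. The later steps are of three kinds.

- From chart to chart, (9) leaves at most $C(1+d_j+d_{j'})^2$ choices.
- Between a triangle and a chart, $\rho_j$ is bounded, and there are at most $C(1+d_j)^2$ choices.
- Across an edge $xy$, the third vertex lies in two discs of radius $C(1+s_x+s_y)$.

The edge values, and the periods attached to the links outside the tree, have similar polynomial bounds. All these polynomials are summable against the exponential in (14), which gives a factor $C$ per node.

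The frozen values in an inactive chart give a Gaussian sum, with a factor $C$ per vertex. This is absorbed using the first claim of Lemma 6, and (14) follows.

We can run the same count with every vertex frozen. Together with (3), and the bound $C^{|T|}$ on the number of triangulations, it shows that all our integrals over configurations converge absolutely.

We also need the spacing $\lambda$ to be stable. Let $\lambda'=\lambda(\Phi',L')$, where $L$ is large and $L'/L$ is bounded above and below. Then
$$|\lambda-\lambda'|^2\le C\big(\|\Phi-\Phi'\|+L^{-2}\log L\big). \tag{15}$$
By symmetry we may assume $p'\ge p$. Apply Lemma 6 and (14) to the perfect triangulation of side $L'$ and period $\lambda'L'$, for which $\mathcal N\le C$. Rigidity applied to $EX$ gives $\mathcal G\ge cL'^2(\lambda-\lambda')^2$ on every cell. By Jensen's inequality and (R1), inserting the anchor costs at most $L^C$. Hence
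$$0\le\log Z_{L'}(\lambda';\Phi')-pA_0\lambda'^2L'^2/b^2\le-cL'^2(\lambda-\lambda')^2+L'^2\|\Phi-\Phi'\|+C\log L,$$
which is (15).

### 5.5 Counting stressed charts

Let $\Lambda\ge10^4$ be a large absolute integer, and put $\ell_l=\Lambda^l$ for $l\ge1$. An *$l$-cluster* is a maximal set of defects connected by steps of graph distance at most $100\ell_l$.

Write $\ell=\ell_l$. A *ring* for an $l$-cluster $\gamma$ is an orientation preserving embedding $\iota$ of $\{\ell\le\|y\|\le10\ell\}$ into $T\setminus\mathcal D$ with two properties:

- its inner boundary bounds a disc whose set of defects is $\gamma$;
- within the disc and the annulus, every vertex is within $20\ell$ of every defect, and the annulus is at least $\ell/2$ from the defects.

Numbers $\lambda_l$ will be chosen in Section 6. Define
$$\operatorname{dev}_\iota=\min_{c,\ |R|=1}\ell^{-2}\Big(\sum|X-c-\lambda_lRy|^2+\sum t^2\Big),$$
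where the sums are over the annulus.

Fix a smooth function $\theta$ with values in $[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put $\theta_\iota=\theta(\operatorname{dev}_\iota/(E_0\log\ell))$, where $E_0$ is a large constant. The first two derivatives of $\theta_\iota$ are bounded uniformly in $b$. Let $\theta_\gamma$ be the average of $\theta_\iota$ over the rings of $\gamma$, or $0$ if there are none. Put
$$\Omega_k=\prod_{l<k}\ \prod_{l\text{-clusters }\gamma}(1-\theta_\gamma).$$
Thus $\Omega_k$ vanishes if some cluster below level $k$ has rings and all of them are unstrained.

For the rest of this section, assume that
$$L=\ell_k^2,\qquad\mathbb T=\mathbb C/\lambda L\mathbb L,\qquad|\lambda_l-\lambda|\le C/\ell_l\quad(l<k). \tag{16}$$
Let $n_l$ be the number of $l$-clusters, let $n_0=|\mathcal D|$, and put $M=n_0+\dots+n_k$.

**Lemma 7.** *Let $\nu$ be as in Lemma 6, and supported where $\Omega_k\ne0$. For every $\Gamma$ there is a $C_\Gamma$ such that, for large $b$,*
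$$\mathcal N+M+(|T|-CL^2)_+\le C\mathcal G/\Gamma+C_\Gamma\bar\Upsilon+C .$$

*Proof.* Call a chart *stressed* if $d_j\ge\Gamma$, and call a small non-defect vertex *stressed* if $EW_x\ge\Gamma$. The number $n_*$ of stressed items is at most $\mathcal G/\Gamma$. Since $\sum EW_x\le C(\mathcal G+|T|)$, inequality (3) gives
$$|T|\le C(L^2+\mathcal G/b^2+\bar\Upsilon). \tag{17}$$

*Necks.* Call $x$ a *neck* if $r=r(x)<\lfloor L/10\rfloor$ and no defect lies within $100(r+1)$ of $x$. The hexagon of radius $100(r+1)$ then immerses around $x$, and two of its points within radius $r+1$ have the same image. These points are related by a local symmetry of the immersion. It cannot be a rotation, because the immersion is injective near the center of rotation. So it is a translation $u$, with $2r<\|u\|\le2r+2$.

The increment of $X$ along $u$ is a period of $\mathbb T$, so it is zero or has length at least $\lambda L$. By rigidity, $W$ has average at least $cb^2$ within distance $3(r+1)$ of $x$. The function $r$ is constant on this ball, so the ball meets a stressed item of comparable size. Hence necks contribute at most $Cn_*$ to $\mathcal N$.

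*Bounding $\mathcal N$.* Give $T$ the metric in which its triangles are unit equilateral. Graph distance lies between this distance and twice this distance.

Let $N_u$ be the $u$-neighborhood of a set of defects, and suppose that it contains no other defect. Let $\kappa=\frac\pi3\sum(6-\deg x)$ be its curvature, and let $\mathcal L(u)$ be the length of its boundary. The boundary consists of arcs of radius $u$ that meet at inward corners. Differentiating their lengths and using the Gauss–Bonnet formula gives Fiala's inequality,
$$\mathcal L'(u)\le2\pi\,\#\{\text{components of }N_u\}-\kappa. \tag{18}$$

Apply this to all of $\mathcal D$, for which $\kappa=0$. For $u\ge50\ell_l$ there are at most $n_l$ components. Since $n_l$ is decreasing and $L=\ell_k^2$, we get $\int_1^{20L}\mathcal L(u)u^{-2}du\le CM$.

This bounds the contribution to $\mathcal N$ of the vertices that are not necks and have $r<\lfloor L/10\rfloor$. The vertices with $r=\lfloor L/10\rfloor$ contribute at most $C|T|/L^2$. So
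$$\mathcal N\le C\big(M+n_*+|T|/L^2\big). \tag{19}$$

*Bounding $M$.* The levels below a constant $l_0(\Gamma)$, together with level $k$, contribute at most $C_\Gamma|\mathcal D|$. Consider $l_0\le l<k$, and put $\ell=\ell_l$ and $u_0=50\ell_{l-1}$.

For an $l$-cluster $\gamma$, let $\nu_\gamma$ be the number of $(l-1)$-clusters in it, and put $P_\gamma=\mathcal L_\gamma(u_0)/\ell$. The neighborhoods $N_{25\ell}(\gamma)$ of distinct $l$-clusters are disjoint. By (18), the sum of $P_\gamma$ over all $\gamma$ and $l$ is at most $C_0M/\Lambda$, with $C_0$ absolute.

Call $\gamma$ *simple* if:

- $\nu_\gamma=1$;
- $P_\gamma\le1/100$;
- $\operatorname{diam}\gamma\le\ell/100$;
- $N_{22\ell}(\gamma)$ contains no loop that is noncontractible in $T$.

We bound the sum of $\nu_\gamma$ over the clusters that are not simple, at all levels, according to the first condition that fails.

- The first condition contributes at most $2|\mathcal D|$, by telescoping.
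- The second contributes at most $100C_0M/\Lambda$.
- For the third, bound the diameter by the total length of the edges of a minimal spanning tree of $\mathcal D$ that lie in $\gamma$. An edge of length $d$ contributes $\sum_{l:\,d\le100\ell_l}100d/\ell_l\le C$. The total is at most $C|\mathcal D|$.
- If only the fourth fails, there is a noncontractible loop of at most $100\ell$ edges in $N_{25\ell}(\gamma)$. Its image has length at least $\lambda L$, so it contributes at least $c\ell_k^3$ to $\bar\Upsilon+\mathcal G/b^2$. There are only $k$ levels, so the total is at most $C(\bar\Upsilon+\mathcal G/b^2)$.

Since $\mathcal L_\gamma(21\ell)\ge0$, inequality (18) also gives $\kappa_\gamma\le2\pi\nu_\gamma+P_\gamma$. The curvatures sum to zero. So, at each level,
$$\#\{\gamma:\kappa_\gamma\le-2\pi\}\le\sum_{\kappa_\gamma>0}(\nu_\gamma+P_\gamma). \tag{20}$$

We claim that every simple $\gamma$ with $\kappa_\gamma>-2\pi$ has a stressed item at a distance between $u_0/2$ and $24\ell$ from it. Each item serves boundedly many pairs $(\gamma,l)$. So the claim, the list above and (20) give
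$$M\le Cn_*+C_\Gamma\bar\Upsilon+C\mathcal G/b^2+C_0'M/\Lambda,$$
with $C_0'$ absolute. Fix $\Lambda\ge2C_0'$. The lemma then follows from (17) and (19).

*Proof of the claim.* Suppose there is no such item, and put $\mathcal A=N_{21\ell}(\gamma)\setminus N_{u_0}(\gamma)$. Then $\mathcal A$ contains no neck, and by (18) it has area at most $C\ell^2$. So it is covered by boundedly many unstressed charts with radii comparable to $\ell$.

Follow a cycle of these charts. The lift of $X$ returns to itself, so by (9) the fitted motion returns to itself up to $C\sqrt\Gamma$. A nontrivial change of lattice coordinates would move it by at least $cb$. Hence lattice coordinates $y$ are single valued on each component of $\mathcal A$.

The set $N_{u_0}(\gamma)$ is connected and $N_{21\ell}(\gamma)$ is planar. So each component of $\mathcal A$ meets exactly one boundary curve of $N_{u_0}(\gamma)$, and this curve has length at most $\ell/100$. Put the origin of the coordinates at a lattice point near that curve. Shortest paths to $\gamma$ are straight in these coordinates, so $|y|$ differs from the distance to $\gamma$ by at most $\ell/20$.

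It follows that the part of $\mathcal A$ with $\ell\le\|y\|\le10\ell$ is a finite covering of the lattice annulus. It is nonempty, since $N_{21\ell}(\gamma)\ne T$. Suppose it has $q$ components, of degrees $m_1,\dots,m_q$. The Gauss–Bonnet formula for the region inside gives
$$\kappa_\gamma=2\pi\Big(2-q-\sum m_i\Big).$$
Since $\kappa_\gamma>-2\pi$, we have $q=m_1=1$. So $\gamma$ has a ring.

All rings of $\gamma$ lie in $\mathcal A$. By (9), (R1) and (16),
$$E\max_\iota\operatorname{dev}_\iota\le C(\Gamma+\log\ell).$$
On the other hand, $\Omega_k\ne0$ forces $\max_\iota\operatorname{dev}_\iota>E_0\log\ell$. This is a contradiction if $E_0=2C$ and $l_0$ is large. This choice fixes $E_0$. ∎

### 5.6 Summing over triangulations

For a rooted pair $(T,\mathcal D)$, put
$$I(T,\mathcal D)=e^{(|T|-CL^2)_+}\int_{\Omega_k\ne0}\alpha\,e^{-H}d\phi,$$
with $C$ as in Lemma 7.

**Theorem 8.** *Assume (16). Then $\sum_TI(T,\emptyset)\le L^C$. For every $A$, if $K$ and $b$ are large enough, independently of $k$, then*
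$$\sum_{T,\ \mathcal D\ne\emptyset}I(T,\mathcal D)\le e^{-K/8}L^{-A}.$$

*Proof.* On each cell, let $\nu$ be the normalized integrand. The logarithm of the integral over the cell is then $E\log\alpha-EH+\operatorname{Ent}(\nu)$. Apply Lemmas 6 and 7 with $\Gamma$ large, and sum using (14). For any fixed $A'$ and large $K,b$, this gives
$$I(T,\mathcal D)\le L^C\exp\big(CA'-A'(\mathcal N+M)-\tfrac K4|\mathcal D|\big). \tag{21}$$

We now count the pairs $(T,\mathcal D)$. Regard $T$ as a flat surface with marked points $\mathcal D$, or with the root marked if $\mathcal D$ is empty. Take its Delaunay triangulation (Masur and Smillie, 1991), which contains a minimal spanning tree of the marked points.

There are at most $C^{|\mathcal D|+1}$ choices for the combinatorial type, the spanning tree, and the rotations that relate lattice frames in adjacent triangles. Every edge is a lattice vector. The vectors of the tree edges and of two further edges determine all the others, by peeling a dual spanning tree. Together these data determine $T$.

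The two further edges and the root have at most $C|T|^C$ choices. At most $n_l$ tree edges are longer than $100\ell_l$, and the total length of the tree is at most $2|T|$. Hence, over the tree edges,
$$\sum\log(2+\text{length})\le CM+C|T|/L^2 .$$
Also $|T|\le L^2\mathcal N$. So the number of rooted pairs with $\mathcal N+M\le m$ is at most $L^Ce^{Cm}$.

Now sum (21). For $\mathcal D=\emptyset$, take $A'$ to be a large constant. For $\mathcal D\ne\emptyset$, use $M\ge k\ge c\log L$ and take $A'$ large in terms of $A$. ∎

## 6 Removing the defects

We construct invariant interactions $\Phi_1=0,\Phi_2,\dots$ such that
$$\|\Phi_k\|_{\kappa_k}\text{ is small, where }\kappa_k=\ell_k^{-3},\qquad\text{and}\qquad\|\Phi_{k+1}-\Phi_k\|\le\ell_k^{-4}. \tag{22}$$
Put $\lambda_k=\lambda(\Phi_k,\ell_k^2)$. By (15) and (22), the spacing condition in (16) holds for $\Phi_k$.

Suppose that $\Phi_1,\dots,\Phi_k$ have been constructed, and write $\ell=\ell_k$ and $L=\ell^2$.

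### 6.1 Bounding the weight of a cluster

A *filling* is a triangulated disc with defects that can occur inside a ring of a $k$-cluster. Let $N$ be the number of vertices in the filling and the annulus together.

Fix the field on the *collar* $9\ell\le\|y\|\le10\ell$, and integrate over the field inside it. Among the terms $\Phi_S$ that involve this inner field, call those with $S$ inside the disc and annulus *short*, and call the others *long*. Long terms have $|S|\ge\ell/2$.

Using only the short terms, define two integrals:

- $Z^0$ is the integral of the weight for the perfect hexagon;
- $Z^+$ is the integral for the filling, with $|\omega|$ replaced by its bound (2), over the set where $\operatorname{dev}_\iota\le2E_0\log\ell$ and the filling's factors in $\Omega_k$ are nonzero.

Those factors depend only on the part of the configuration inside $\|y\|\le3\ell$.

**Lemma 9.** *Fix $A$ and $B$. Suppose that $\|\Phi\|$ is small and $\|\Phi-\Phi_k\|\le B\ell^{-4}\log\ell$, where $\Phi$ need not be invariant. If $K$ and $b$ are large, then*
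$$\sum_{\text{fillings}}e^{N/\ell^4}\sup_{\text{collar}}\frac{Z^+}{Z^0}\le e^{-K/8}\ell^{-A}.$$

*Proof.* Replacing $\Phi$ by $\Phi_k$ changes the ratio by a factor of at most $\exp(\|\Phi-\Phi_k\|(N+C\ell^2))$. This factor, and factors $e^{O(N/\ell^4)}$, are absorbed by $\ell^{C(B+1)}e^{(N-CL^2)_+}$.

Let $T'$ be the reference torus with the filling inserted, rooted far from the filling. By Theorem 8, it suffices to show for $\Phi=\Phi_k$ that
$$Z^+/Z^0\le\ell^Ce^{N/\ell^4}\int_{\Omega_k\ne0}\alpha\,e^{-H}\,d\phi, \tag{23}$$
where the integral is over fields on $T'$.

Apply a rigid motion determined by the collar. We may then assume that the field in $Z^+$ is within mean square distance $C\log\ell$ of $\lambda y$ on the annulus. Let $\phi_1$ have the normalized law of $Z^+$, represented with equality in (4). Let $\phi_2=\lambda y+\psi$, where $\psi$ is a reference field driven by the same motions on the free sites of the annulus. By (R1), the difference $w=\phi_1-\phi_2$ satisfies $\ell^{-2}E\sum|w|^2\le C\log\ell$ on the annulus.

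Let $f$ be $C/\ell$-Lipschitz, equal to $0$ inside radius $4\ell$ and to $\pi/2$ outside radius $8\ell$. Put $\chi=\sin^2f$ and
$$\phi_3=\chi\phi_1+(1-\chi)\phi_2,\qquad\phi_4=(1-\chi)\phi_1+\chi\phi_2 .$$
Then $\phi_3$ is a field on the perfect hexagon with the given collar, and $\phi_4$ is a field on $T'$ with $\Omega_k\ne0$. By convexity, the sum of all the terms $\mathcal E_i$ does not increase when $(\phi_1,\phi_2)$ is replaced by $(\phi_3,\phi_4)$.

Terms with $|S|\ge\ell/2$ change the total energy by at most $C+N/\ell^4$. Terms on which $\chi$ is constant are merely exchanged. Each remaining term $U$ changes by minus an average of $U''[\chi w,(1-\chi)w]$.

Put $\tilde w=w\sin f\cos f$, which has finite support. The product rule gives
$$W_x''[\chi w,(1-\chi)w]=W_x''[\tilde w,\tilde w]+O\big(|\nabla_x\tilde w||w|/\ell+|w|^2/\ell^2\big),$$
where $|w|$ is the maximum over the star. The terms from $\Phi$ are at most $C\|\Phi\|\sum(|\nabla\tilde w|^2+|w|^2/\ell^2)$ in absolute value. By (1) and Lemma 3, $\sum W''_x[\tilde w,\tilde w]\ge c\sum|\nabla\tilde w|^2$.

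So the expected energy increases by at most $C\log\ell+N/\ell^4$. After a translation, the anchor costs $C\log\ell$, by (R1). The reference partition function equals $1$. Now (4) and the Gibbs variational principle, applied to $\phi_3$ and $\phi_4$, give (23). ∎

### 6.2 Updating the interaction

For $0\le s\le1$, define
$$Z_{k,s}(\Phi)=\int\Omega_k\prod_{k\text{-clusters }\gamma}(1-s\theta_\gamma)\ \prod\omega\ \exp\Big(-\sum_{x\notin\mathcal D}W_x-\sum_S\Phi_S\Big).$$
Note that $Z_{k,1}=Z_{k+1,0}$. We look for a path $\Phi(s)$ that keeps this integral constant on every torus.

Differentiation in $s$ selects a $k$-cluster $\gamma$ and one of its $N_\gamma$ rings $\iota$, with a factor $-\theta_\iota/N_\gamma$. Replace the inside of the ring by the perfect lattice. All other defects are more than $80\ell$ from the disc and annulus. Their clusters, rings and weights are therefore unchanged, and do not involve the inner field.

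Hence the derivative equals the original integral with the factor $-\sum_\iota\mathcal W_\iota$ inserted. The sum is over embeddings of the defect-free hexagon of radius $10\ell$, and $\mathcal W_\iota$ is a ratio of two integrals over the inner field.

- The denominator is the weight of the perfect hexagon, including the long terms.
- The numerator is a sum over the fillings whose defects are more than $100\ell$ from all other defects. Each has its signed weight, including the long terms and its factors in $\Omega_k$, multiplied by $\theta_\iota/N_\gamma$.

We show next that $F(\Phi)=-\sum_\iota\mathcal W_\iota$ is itself an interaction. It then follows that $Z_{k,s}(\Phi(s))$ is constant along any solution of
$$\partial_s\Phi=F(\Phi). \tag{24}$$

**Lemma 10.** *Fix $B$ and $\varepsilon>0$, and take $K$ and $b$ large. Let $\kappa'<\kappa\le\kappa_k$. On the set of $\Phi$ as in Lemma 9 with $\|\Phi\|_\kappa$ small,*
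$$\|F(\Phi)\|_{\kappa'}\le\frac{\varepsilon\ell^{-20}}{\kappa-\kappa'}.$$
*The same quantity bounds the Lipschitz constants of $F$ with respect to $\|\cdot\|_\kappa$ and with respect to the parameter $h$ in $\omega^h$. If $h=0$, then $F$ preserves invariance.*

*Proof.* Given a filling, let $S_0$ consist of the hexagon and the outside vertices within $100\ell$ of the filling's defects. The isolation condition says exactly that $S_0$ is defect free. The number $N_\gamma$ is determined by the filling and the stars of $S_0$.

A shortest path through vertices of degree six can be straightened into two straight segments. Hence $|S_0|\le C\ell^3$. For the same reason, a search that starts in $S_0$ can locate $\iota$ after one of at most $C\ell^3$ choices.

Expand the exponential of the long terms in the numerator. Write the denominator as $Z^0(1+f)$, expand $f$ in the long terms, and use the geometric series for $(1+f)^{-1}$.

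Each resulting term is indexed by a filling and a finite list of long terms. It is present exactly when the union $S$ of $S_0$ and the outside parts of those long terms is defect free. It depends only on the stars of $S$. This expresses $F(\Phi)$ as an interaction, and the expression respects rotations.

We next bound derivatives in the collar. Whenever the numerator is nonzero, the annulus is within $C\ell^2$ of a rigid motion. So two derivatives of the short part of the numerator cost at most $C(N\ell)^C$ relative to $Z^+$.

For such a collar, the energy in $Z^0$ has Hessian between $c\ell^{-2}$ and $C$. Its gradient at the rigid motion is $O(\ell^3)$. So two derivatives of $1/Z^0$, or of an expectation under the corresponding law, cost at most $C\ell^{20}$.

Finally, we describe searches that build $S$ from any edge in it.

- If the edge starts in $S_0$, choose the position of $\iota$ and then the filling.
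- If it starts in a long term, choose a search for that term, of length $m$. Choose the step at which it first meets the hexagon, in at most $m$ ways. Then choose the position of $\iota$ and the filling. Up to that step the search is the same with or without the filling. Afterwards it can be simulated, because the filling is known.
- For each other long term, choose a starting vertex and a search.

Suppose the long terms have lengths $m_i\ge\ell/2$, so that the total length is $m\le C\ell^3+\sum m_i$. Then
$$m^{100}e^{\kappa'm}\le C\ell^{300}\prod_i(3/\ell)^{100}m_i^{100}e^{\kappa'm_i}.$$
Summing over one additional long term, including the cost of derivatives, gives a factor of at most $CN\ell^{-70}\|\Phi\|_\kappa$. In the denominator $N=O(\ell^2)$, so the geometric series converges. The numerator series gives at most $e^{N/(2\ell^4)}$.

The extra factor $m$ in the second case is at most $e^{(\kappa-\kappa')m}/(\kappa-\kappa')$. Altogether,
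$$\|F(\Phi)\|_{\kappa'}\le\frac{\ell^C}{\kappa-\kappa'}\sum_{\text{fillings}}e^{N/\ell^4}\sup\frac{Z^+}{Z^0}.$$
Differentiating in $\Phi$ or in $h$ marks one term in these expansions, at a further cost $C(N\ell)^C$. Lemma 9 with $A$ large completes the proof. ∎

We solve (24) with the abstract Cauchy–Kovalevskaya theorem (Nishida, 1977). It applies to a vector field on balls of radius $R\le1$ in a scale of Banach spaces, whose size and Lipschitz constant are at most $\epsilon/(\kappa-\kappa')$. It gives a solution that stays in the ball for a time $cR\,\Delta\kappa/\epsilon$, where $\Delta\kappa$ is the permitted loss of index.

Take $R$ to be a small multiple of $\ell^{-4}$, take $\Delta\kappa=(\kappa_k-\kappa_{k+1})/2$, and take $\epsilon=\varepsilon\ell^{-20}$. The solution starting from $\Phi_k$ then exists on $[0,1]$. Its endpoint $\Phi_{k+1}$ is invariant and satisfies $\|\Phi_{k+1}-\Phi_k\|_{\kappa_{k+1}}\le C\varepsilon\ell^{-17}$. This proves (22) by induction.

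### 6.3 Proof of Theorem 1

Let $m$ be large. Put $L=\ell_m^2$, $\mathbb T=\mathbb C/\lambda_mL\mathbb L$ and
$$h=C_2L^{-2}\log L,$$
where $C_2$ is a constant chosen below.

Run the same construction with the weights $\omega^h$ and the same cutoffs $\theta_\gamma$. Start from the interaction $\Phi_1^h$ whose only terms are $-h\,o(a_x)$. This produces interactions $\Phi_k^h$.

Compare the two solutions of (24) at level $k$. Iterate the Lipschitz bound of Lemma 10 $j$ times, losing $\Delta\kappa/j$ each time. This gives a geometric series with ratio $C\varepsilon\ell_k^{-17}$. So the difference $\Phi_k^h-\Phi_k$ changes during level $k$ by at most
$$C\varepsilon\ell_k^{-17}\big(h+\|\Phi_k^h-\Phi_k\|_{\kappa_k}\big).$$
By induction, for $k\le m$,
$$\|\Phi_k^h-\Phi_k-\Phi_1^h\|_{\kappa_k}\le h/10. \tag{25}$$
In particular the hypothesis of Lemma 9 holds at every level, with $B$ depending only on $C_2$.

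By Theorem 4, $Z(h)$ is a constant multiple of
$$\tilde Z(h)=e^{-p|\mathbb T|/b^2}Z_{m,0}(\Phi_m^h),$$
where $p$ belongs to $(\Phi_m,L)$. Averaging over translations and over $u_0$ removes the anchor from Theorem 8, at a cost $Cb^3L^2$. The configurations with defects therefore contribute at most $b^3L^{C(1+C_2)-A}$ in absolute value to $\tilde Z(h)$ and to $\tilde Z(0)$.

The defect-free configurations have positive weights. They contribute at most $b^3L^{C_3}$ to $\tilde Z(0)$, where $C_3$ does not depend on $C_2$ or $A$. Fix $C_2=4(C_3+1)$. Then fix $A$ so that the contribution of the defects tends to zero, and finally fix $K$ and $b$.

For a lower bound on $\tilde Z(h)$, keep only the perfect triangulation of side $L$. Its $L^2$ translation symmetries are outweighed by the area of $\mathbb T$, which comes from integrating over $\bar\psi$. For the reference field, $E\,o(a_x)\ge0.9$ when $b$ is large. By Jensen's inequality and (25),
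$$\tilde Z(h)\ge c\,e^{0.8hL^2}-o(1).$$
Since $\log Z$ is convex in $h$, the tilted Strauss law on the torus satisfies, for large $m$,
$$E_h\,O(\tau\mathbb T)\ge\frac{\log Z(h)-\log Z(0)}{h}\ge\frac{L^2}4 .$$
The area of $\tau\mathbb T$ is less than $L^2$, so the mean of $O$ per unit area is at least $1/4$.

These tilted laws are translation invariant, and their conditional intensities are at most $ze^{Ch}$. They therefore have a subsequence that converges on all bounded local measurable functions (Georgii and Zessin, 1993).

Only boundedly many clumps lie near a given window. So $O([0,1]^2)$ is such a function, and the tilt changes the conditional density in the window by a factor $e^{O(h)}\to1$. The limit is a stationary Strauss process with $E\,O([0,1]^2)\ge1/4$. ∎

## 7 Discussion

Theorem 1 shows that the two standard ways of modeling repulsion differ in kind. A Matérn process with bounded thinning radius has one law at every intensity. The Strauss parameters can leave an angle undetermined, so that an isotropic model produces anisotropic patterns in arbitrarily large windows. Inference procedures that assume uniqueness or mixing therefore cannot be justified by those assumptions over the whole Strauss family.

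Several questions remain. We give no numerical values for $n_0$ and $\beta_0$, and we do not locate the transition or determine its order. The theorem also does not cover hard disks. We use $n\to\infty$ to make the walls between clumps Gaussian, and hard disks correspond to $n=1$.

Sections 5 and 6 use the Strauss process only through Theorem 4 and the final passage to the limit. The bounds there apply to any planar model with such a representation.

## A Appendix

We prove Theorem 4. Lengths here are in the original units, and the field $X$ of Section 4 is obtained by dividing by $\tau$. We let $\beta\to\infty$ first and $n\to\infty$ afterwards. Put
$$\delta=\frac1{\beta n},\qquad\tau=\frac\delta{\sqrt n},\qquad u=\frac\delta n,\qquad b=\frac{1+2\delta}\tau,\qquad P_0=\frac{\beta n^2}{2A_0}.$$
The constant $P=P_0+O_n(\log\beta)$ is chosen in Section A.3. Note that $P\varrho^2\to0$, while $\beta\varrho=\beta^{1/3}$.

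### A.1 Augmenting the pattern

The centroids of distinct clumps are at least $1-\varrho^2$ apart. A regular clump and its neighbors therefore span six triangles with sides $1+O(\varrho)$, which we call *solid*. Their circumdiscs contain no other centroid and no event outside the clumps at their vertices. The components of the complement of the solid triangles are called *holes*.

In each hole, choose a boundary edge uniformly and lay down a unit square grid in its frame. Keep the grid points of the hole that are at distance at least $2$ from its boundary. Move each one uniformly in a disc of radius $1/10$. If the hole is the whole torus, use a fixed net in place of the grid.

Let $T$ be the Delaunay triangulation of these dummy points and the vertices of the solid triangles. It contains all the solid triangles. Its edges have length at most $7$, and its degrees are at most $1000$.

A *seed* is a vertex that is not a regular clump. Vertices within graph distance $30$ of a seed are *hard*, and the others are *soft*. For an edge put $g_{xy}=|X_y-X_x|-1$, and define
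$$d_{xy}=\tfrac12g_{xy}+\tau t_{xy},\qquad\xi_{xy}=(d_{xy}-\delta)/\tau .$$
We regard $d_{xy}$ as the distance from $X_x$ to a wall facing $y$. The two walls of an edge are at distance $1$ from each other.

For an edge with a soft endpoint, let $uG_{xy}$ be the signed distance from clump $x$ to its wall. That is, $uG_{xy}$ is $d_{xy}$ minus the largest projection of the clump, measured from $X_x$, in the direction of $y$. The sum $G_{xy}+G_{yx}$ does not depend on $t_{xy}$. Draw $t_{xy}$ uniformly subject to $|G_{xy}-G_{yx}|\le1$. On the other edges, draw $t_{xy}$ uniformly from $[-\frac12,\frac12]$.

If $G_{xy}+G_{yx}>0$, the two clumps are more than $1$ apart. Conversely, if they are more than $1$ apart, then $G_{xy}+G_{yx}\ge-4\varrho^2/u$. Up to a constant, the separation constraint and the density of the wall therefore give the edge factor $J+J'$, where
$$J=1\{G_{xy}+G_{yx}>0,\ |G_{xy}-G_{yx}|\le1\},\qquad0\le J'\le1\{-4\varrho^2/u\le G_{xy}+G_{yx}\le0\}. \tag{26}$$
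Both vanish unless $G_{xy},G_{yx}\ge-1$. Note that $\varrho^2/u\to0$.

We now sum over abstract triangulations, imposing only local conditions.

- At a soft vertex, the clump has diameter at most $\varrho$. The star is embedded and positively oriented, with spokes of length at most $1+\varrho$ and all edges of length at least $1-\varrho^2$. All walls in the star have $|d|\le C\varrho$.
- For each component of the hard vertices, the union of its stars is embedded and positively oriented. The events and auxiliary variables in it obey the rules above.

These conditions make $X$ a local homeomorphism of degree one, and hence a homeomorphism. So they describe the augmented patterns exactly.

The density is now a product of factors for soft vertices, hard components, and edges as in (26). This is because a soft clump can interact only with its six neighbors.

Next we distribute the constant $e^{-P\cdot\text{area}}$ among these factors. A solid triangle has area
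$$\frac{A_0}2+\frac1{2\sqrt3}\sum_eg_e+O(\varrho^2).$$
For a triangle with a soft vertex, divide the first and last terms equally among its vertices. Divide each $g_{xy}$ between $x$ and $y$ as $d_{xy}+d_{yx}$. A soft vertex thus receives
$$A_0+\frac1{\sqrt3}\sum_yd_{xy}+O(\varrho^2).$$
A hard component receives the shares of its vertices and the area of its all-hard triangles. We also give it $\frac{A_0}6\sum(6-\deg x)$. These last terms sum to zero over the torus.

### A.2 The hard components

We show that a hard component $\gamma$ has weight at most $\exp(-c_n\beta\varrho|\gamma|)$.

For an event $q$ in the component, let $m_q$ count the events within distance $1$ of $q$, including $q$ itself. Let $I$ be the Matérn type-II thinning of these events: order them at random, and keep those that precede all their neighbors. Then $E|I|=\sum1/m_q$, and
$$N_2-\Big(n-\frac12\Big)N=\sum_q\Big(\frac{m_q}2-n\Big)=\sum_q\frac{(m_q-n)^2}{2m_q}-\frac{n^2}2E|I|. \tag{27}$$

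The set $I$ contains one uniformly chosen event from each clump, independently for different clumps. Area is multilinear in the boundary vertices. So replacing centroids by these representatives preserves the expected area of the all-hard region.

Extend $I$ to a maximal 1-separated set. Its Delaunay triangulation contains the solid all-hard triangles. Every Delaunay triangle has sides at least $1$ and circumradius at most $1$. Its largest angle therefore lies in $[\pi/3,2\pi/3]$, and its area is at least $A_0/2$. Call the difference its *excess*.

Count the incidences between vertices and triangles. By Euler's formula, $\sum(6-\deg x)$ does not depend on how the holes are triangulated. Also $d_{xy}\ge-u$ on an edge with a soft endpoint, and $g_{xy}\ge-\varrho^2$ on every solid edge. So the area assigned to $\gamma$ is at least
$$A_0E|I|+E\big[\text{total excess}+A_0\cdot\#\text{added points}\big]-C|\gamma|/P. \tag{28}$$
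After multiplication by $P_0$, the first term cancels $\beta$ times the last term of (27).

We claim that within distance $10$ of each seed $v$, the remaining nonnegative terms of (27) and (28) total at least $c_n\varrho$.

This is clear if some $m_q\ne n$ there. Otherwise there are at most $Cn$ events nearby, so each ordering of them has probability at least $c_n$.

Suppose that, for some ordering, the disc of radius $6$ about $v$ is not covered by triangles of $I$ with sides at most $1+\varrho/100$. Then there is an added point nearby, or a Delaunay triangle with a longer side. Such a triangle has excess at least $c\varrho$, unless it is close to the triangle with sides $1,1,\sqrt3$. In that case the triangle across its long side has excess at least $c$. So the claim holds in this case.

It remains to rule out the possibility that this covering holds for every ordering. Suppose it does, and take a maximal independent set $I_0$ of events. This set is a value of $I$, obtained by ordering its members first.

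Let $q\notin I_0$ be an event within distance $3$ of $v$. Order $q$ first and $I_0$ next. This replaces the neighbors of $q$ in $I_0$ by $q$. Before and after the replacement, the same polygon is tiled by nearly unit equilateral triangles. So $q$ has exactly one neighbor $x$ in $I_0$.

The event $q$ then lies within $1+\varrho/100$ of the six lattice neighbors of $x$, and hence within $\varrho/10$ of $x$. Repeating the argument with $q$ in place of $x$ shows that events attached to different points of $I_0$ are more than $1$ apart.

So the events near $v$ form clumps, each of size $m_q=n$, and the clump nearest to $v$ is regular. This is impossible for a seed, and the claim follows.

A fixed fraction of the vertices of $\gamma$ are well separated seeds. Integrating over the events costs at most $C_n^{|\gamma|}$, because the remaining activity $ze^{-\beta(n-1/2)}$ is at most $2$. The auxiliary densities and the difference $P-P_0$ cost at most $\exp(C_n|\gamma|\log\beta)$. This proves the stated bound.

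Since $\Upsilon_x\le C_n\log\beta$ at hard vertices, the bound is stronger than (2) for every $K$ once $\beta$ is large.

### A.3 The soft vertices

Fix the field. Integrate the factor of a soft vertex $x$ over its $n$ events, with their centroid fixed. This gives a measure $\mu_x$ for $G=(G_{xy})_y\in[-1,\infty)^6$.

In units of $\delta$, the six walls are at distances $d_k=1+\xi_k/\sqrt n$ from $X_x$. Let $A(d)$ and $\bar x(d)$ be the area and centroid of the polygon that they enclose. Its normals are within $O(\varrho)$ of those of a regular hexagon, and this error vanishes as $\beta\to\infty$.

Up to a constant and a factor $1+o(1)$, the mass of $\{G\ge0\}$ is
$$A(d)^n\exp\Big(-\frac n3\sum_kd_k\Big)f_d(0), \tag{29}$$
where $f_d$ is the density of $\sqrt n$ times the mean of $n$ uniform points in the polygon.

Near $d=(1,\dots,1)$ we have $A(d)=3^{-1/2}\sum_k(2d_kd_{k+1}-d_k^2)$. On the $j$th Fourier mode this quadratic form has eigenvalue $3^{-1/2}(2\cos(j\pi/3)-1)$. Hence $\frac13\sum d_k-\log A(d)$ has a critical point there. Its Hessian is positive except on the two translation modes, where it vanishes.

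The local central limit theorem for $f_d(0)$ supplies a positive quadratic form on those two modes. So, after normalization, (29) converges to $e^{-q(\xi)}$ locally uniformly in $\xi$. Here $q$ is a fixed positive definite form on $\mathbb R^6$ with cyclic symmetry.

Consider the part of $\mu_x$ on which six distinct events attain the six extreme projections. Its density is given by (29) at $d-G/n$, with the following changes. Six of the events are placed on the six sides, and there is a factor $(1+o(1))\prod_k(\text{length of side }k)/A$. This density converges to
$$e^{-q(\xi)}\prod_k\tfrac13e^{-G_k/3}.$$
By (29) at $d+1/n$, the total mass of $\mu_x$ converges to the integral of this limit. By Scheffé's lemma, $\mu_x$ converges in total variation.

Let $\pi$ be the multiple of $e^{-G/3}dG$ on $[-1,\infty)$ with $\iint J\,d\pi\,d\pi=1$. Choose $P$ so that $e^{-(P-P_0)A_0}$ cancels all the constant factors attached to a soft vertex and its half-edges. Then $P-P_0=O_n(\log\beta)$, and
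$$\mu_x\to e^{-q(\xi)}\pi^{\otimes6}\quad\text{in total variation, locally uniformly in }\xi. \tag{30}$$

We also need a bound for all $\xi$. Apply (29) to $d'=d+1/n$. Its entries are nonnegative, because the centroid lies in the polygon. Let $\bar d$ be their mean.

The perimeter is at most $4\sqrt3\,\bar d$. So the isoperimetric inequality for hexagons gives $A\le2\sqrt3\,\bar d^{\,2}$, with equality only for a regular hexagon.

Split the $n$ points into two halves. The mean of each half, multiplied by $\sqrt n$, has a log-concave density bounded by $C/A$. If the overall mean is zero, one of the halves deviates from its expectation by at least $|\bar x|$. Hoeffding's inequality therefore gives
$$f_{d'}(0)\le CA^{-1}\exp\big(-cn|\bar x|^2/\bar d^{\,2}\big).$$

The function
$$2\bar d-2-\log\frac{A}{2\sqrt3}+c\,\frac{|\bar x|^2}{\bar d^{\,2}}$$
is nonnegative and vanishes only at $(1,\dots,1)$. It has a positive definite Hessian there, and it grows at least linearly at infinity. Hence
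$$\|\mu_x\|\le C\exp\Big(-c\sum_k\min(\xi_k^2,\sqrt n|\xi_k|)\Big). \tag{31}$$

So far, each vertex controls only its own six half-edges. Put $\varphi(\xi)=\min(\xi^2,\sqrt n+\sqrt{|\xi|})$. For a small fixed $c_2$, multiply $\mu_x$ by
$$\exp\Big(4c_2\sum_{\text{half-edges at }x}\varphi(\xi)-c_2\sum_{\text{half-edges in the star}}\varphi(\xi)\Big).$$
Each half-edge lies in four stars, so these factors cancel except next to hard components. There the leftover factor is at most $\exp(C_n\beta^{1/6}|\gamma|)$, and the bound of Section A.2 absorbs it.

The modified measure satisfies (30) with $q$ replaced by a form that is positive definite in all 24 half-edges of the star. The edge lengths determine a star infinitesimally, up to rigid motions. Linearizing them therefore gives a positive definite form $Q$ as in Section 4, which does not depend on $n$ or $\beta$.

By (31), the modified measure has mass at most $C\exp(-c\sum\varphi(\xi))$, where the sum is over the star. It vanishes unless $s_x\le Cb$. The function $e^{-W_x}$ is at most $e^{-c\Delta^2}$, and it is uniformly small when the conditions on the star fail.

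Combining these bounds with (30), we obtain for every fixed $K'$, uniformly in the field,
$$\|\mu_x\|\le C_{K'}e^{-K'\Upsilon_x},\qquad\big\|\mu_x-e^{-W_x}\pi^{\otimes6}\big\|\le o(1)\,e^{-K'\Upsilon_x}. \tag{32}$$

### A.4 The expansion

Expand the product of the edge factors $J+J'$. At each soft vertex that has no $J'$ edge, expand further:
$$\mu_x=e^{-W_x}\pi^{\otimes6}+\big(\mu_x-e^{-W_x}\pi^{\otimes6}\big).$$
Let $\mathcal D$ consist of the hard vertices, the endpoints of $J'$ edges, and the vertices that take the second term.

Now integrate out the events and the variables $G$. An edge between two non-defect vertices gives the factor $1$. Since $\pi^{\otimes6}$ is a product measure, the remaining integral factorizes over the components of $\mathcal D$. Summing over the at most $C^{|\gamma|}$ choices within a component defines $\omega^0(\gamma)$. It is local and rotation invariant.

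It remains to check (2).

- Hard vertices are covered by Section A.2, with enough room to pay for their soft neighbors.
- Vertices that take the second term are covered by (32).
- Among the soft endpoints of $J'$ edges, choose an independent set containing at least one seventh of them, and fix the events at all other vertices. By (26), each chosen vertex has one variable $G$ confined to an interval of length $o(1)$. By (32), it contributes at most $o(1)e^{-K'\Upsilon_x}$. Each of the other endpoints contributes at most $C_{K'}e^{-K'\Upsilon_x}$.

This proves (2) for any given $K$.

Finally, the tilt multiplies the factor of each regular vertex by $e^{h\,o(a_x)}$. Keep these factors explicit outside $\mathcal D$, and include the others in $\omega^h$. Then $\omega^h$ and $\partial_h\omega^h$ satisfy (2), with $K$ reduced by a constant. This completes the proof of Theorem 4. ∎
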